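\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}\renewcommand{\AA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\kk}{\mathsf k}\newcommand{\QQ}{\mathbf Q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cH}{\mathcal H}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cK}{\mathcal K}\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Fr}{Fr}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\ad}{ad}
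\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\str}{str}\DeclareMathOperator{\gr}{gr}

\title{Local systems for semisimple groups and Higgs bundles\\ over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any split semisimple group. We count the Frobenius-fixed $\ell$-adic $G$-local systems with generic tame monodromy on a curve over a finite field of large characteristic. After a field extension of bounded degree, their number is a power of $q$ times the number of points of the moduli space of stable parabolic $G$-Higgs bundles. The proof uses no automorphic forms on groups other than $\mathrm{GL}_n$. It combines a fixed point formula on a $p$-adic moduli space of connections with a calculation of the action of the inverse Cartier transform on the perverse filtration of the Hitchin system.
\end{abstract}
\maketitle
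{\small\tableofcontents}

\section{Main results}

\subsection{Counting local systems}
Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, and let $S\subset X(\F_q)$ satisfy $2g-2+\#S>0$. Put $p=\operatorname{char}\F_q$ and $\kk=\overline\F_q$.

Dobrovolska, Ginzburg and Travkin \cite[\S1.5]{DGT} expressed the number of Frobenius-fixed $\mathrm{GL}_n$-local systems on $X\smallsetminus S$ with generic tame monodromy in terms of Higgs bundles. They asked for an analogue for other reductive groups. Their argument passes through the Langlands correspondence and through indecomposable parabolic bundles, and neither step is available in general. We prove such a formula for every semisimple group.

Fix a split semisimple group $G$ with maximal torus $T$ and Weyl group $W_G$. Fix an integer $N\ge4$ and homomorphisms $\theta_x:\mu_N\to T$ for $x\in S$.

\begin{defn}
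The tuple $\theta=(\theta_x)$ is \emph{generic} if the following holds. For every maximal parabolic $P\supset T$, with $\chi$ a generator of its character group, and for all $w_x\in W_G$, the character $\prod_x\chi\circ w_x\theta_x$ of $\mu_N$ is nontrivial.
\end{defn}

We assume throughout that $\theta$ is generic. The $\theta_x$ need not be regular. The words \emph{large} and \emph{bounded} refer to constants that depend only on $(G,g,\theta)$.

Fix $\ell\ne p$ and an isomorphism $\mu_N(\kk)\cong\mu_N(\Ql)$. A $G(\Ql)$-local system has \emph{type $\theta$} if, up to conjugacy, inertia at each $x\in S$ acts through its tame quotient $\mu_N$ by $\theta_x$. We consider two counts.
\begin{itemize}
\item $n_m$ is the number of isomorphism classes of local systems of type $\theta$ on $(X\smallsetminus S)_\kk$ that are fixed by the $m$-th power of Frobenius.
\item $n_m^{\rm ar}$ is the number of conjugacy classes of continuous homomorphisms of type $\theta$ from $\pi_1\big((X\smallsetminus S)_{\F_{q^m}}\big)$ to $G(\Ql)$.
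\end{itemize}

Let $\mathcal X$ be the $N$-th root stack of $X$ along $S$. Let $\cM$ be the stack of stable $G$-Higgs bundles on $\mathcal X$ on whose fiber at $x$ the group $\mu_N$ acts by a conjugate of $\theta_x$. These are the stable parabolic (or parahoric) Higgs bundles with weights $\theta$ and nilpotent residues. For large $p$, the stack $\cM$ is smooth and Deligne--Mumford, of dimension
\[2d=(2g-2)\dim G+\textstyle\sum_x\dim G/Z_G(\theta_x).\]
Let $I_c$ be the connected components of its inertia stack, and put $2d_c=\dim I_c$. Points of a stack are counted with weight $1/\#\Aut$. Here this is the same as counting points of the coarse moduli variety.

\begin{thm}\label{main}
There are integers $p_0$ and $e$, depending only on $(G,g,\theta)$, with the following property. For every $(X,S)$ over a finite field $\F_q$ of characteristic $p>p_0$, and every $m$ divisible by $e$,
\[
{\sf(i)}\quad n_m=q^{-md}\cdot\#\cM(\F_{q^m}),\qquad\qquad
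{\sf(ii)}\quad n^{\rm ar}_m=\sum_c q^{-md_c}\cdot\#I_c(\F_{q^m}).
\]
\end{thm}

Thus Langlands parameters are counted by the stringy point count of $\cM$. Let $\mathcal B$ be the complex character variety of a genus $g$ surface with punctures $S$ and local monodromies $\theta_x(e^{2\pi i/N})$. The next statement is the analogue for $G$, along multiples of $e$, of the conjectures of Deligne \cite[2.15]{De2}.

\begin{cor}\label{cor}
For $p>p_0$ and $e\mid m$ one has $n_m=\sum_i a_i\beta_i^m$, where the $\beta_i$ are Weil numbers, the $a_i$ are integers, and $\sum_ia_i=\chi(\mathcal B)$. Moreover, $n_m=\#\pi_0(\mathcal B)\cdot q^{md}+O(q^{m(d-1/2)})$.
\end{cor}

\begin{rems}
{\sf(i)} The question in \cite{DGT} anticipated Higgs bundles for the Langlands dual group. The group in our formula is $G$ itself. For $G_2$, $F_4$ and $E_8$ there is no difference. For the other groups we do not prove a version involving the dual group.

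{\sf(ii)} We do not make $p_0$ explicit, and it depends on $\theta$. The integer $e$ accounts for fields of definition and for the roots of unity in Theorem \ref{phi} below, which we do not determine.
\end{rems}

\subsection{Frobenius and the perverse filtration}
Cohomology of moduli spaces is taken over $\kk$, with coefficients in $\QQ=\overline{\mathbb Q}_2$, whatever $\ell$ is. We suppress Tate twists and write $\str$ for the alternating sum of traces. Let $\Fr$ be the $q$-Frobenius endomorphism. The Hitchin map gives $H^*(\cM)$ a perverse filtration, with graded pieces $\gr_k$ for $0\le k\le2d$.

\begin{thm}\label{phi}
Let $p$ be large. After replacing $\F_q$ by an extension of bounded degree, there is a graded ring automorphism $\Phi$ of $H^*(\cM)$ that commutes with $\Fr^*$, preserves the perverse filtration, and has the following properties.

{\sf(i)} $n_m=\str\Phi^m$ for all $m\ge1$.

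{\sf(ii)} Every eigenvalue of $\Fr^*\circ\,\Phi$ on $\gr_kH^*(\cM)$ is $q^k$ times a root of unity of bounded order.
\end{thm}

Part (ii) is what connects local systems with point counts. It is an arithmetic counterpart of $P=W$. Its proof does not assume that tautological classes generate the cohomology.

\subsection{Relation to earlier works}
The counting problem goes back to Drinfeld \cite{Dr1}. For $\mathrm{GL}_n$ it was studied through the trace formula in \cite{De2}, \cite{Yu1}, \cite{Yu2}. For semisimple groups, Yu \cite{Yu3} counts cuspidal automorphic representations by points of Hitchin stacks. Theorem \ref{main} concerns the Galois side, where we know of no earlier general formula outside type $A$. We do not use the restricted geometric Langlands equivalence \cite{GR}, \cite{OA}, which concerns unramified local systems.

The idea of counting $F$-isocrystals as fixed points on a de Rham moduli space is due to Deligne \cite{De2}. The recent preprint \cite{LF} pursues it for vector bundles. Our fixed point formula is proved independently, by intersection theory on the special fiber.

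The operator $\Phi$ is built from isomorphisms of the kind introduced in \cite{dCZ} and \cite{dCMSZ}. They rest on the nonabelian Hodge theory of Chen--Zhu \cite{CZ} and Herrero--Zhang \cite{HZ1}, \cite{HZ2}. Section \ref{supp} is a variant of Ng\^o's freeness and support theorems \cite[\S7]{Ng}; see \cite{dCKS} for general Lagrangian fibrations. The main new point is the determination of the eigenvalues of $\Phi$.

\subsection{Layout of the paper}
Section \ref{mod} sets up the moduli spaces, and section \ref{supp} describes the summands of the direct image under the Hitchin map. In section \ref{cartier} we construct $\Phi$ and prove Theorem \ref{phi}(ii). Section \ref{fix} contains the fixed point formula. In section \ref{end} we pass from $F$-isocrystals to $\ell$-adic local systems and finish the proofs.

\section{Moduli of $\lambda$-connections}\label{mod}

\subsection{Equivariant objects}\label{setup}
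The orbifold $\mathcal X$ is hyperbolic. By Selberg's lemma, the corresponding Fuchsian group has a finite quotient $\Gamma$ with torsion-free kernel. Hence, for $p\nmid\#\Gamma$ and after an extension of bounded degree, $\mathcal X=[Y/\Gamma]$ for a curve $Y$ of genus at least $2$. Objects on $\mathcal X$ are $\Gamma$-equivariant objects on $Y$.

The \emph{type} $\tau$ of an equivariant $G$-bundle is the collection of conjugacy classes of the homomorphisms $\Gamma_y\to G$, $y\in Y$. We use the types given by $\theta^j$ for $j\in(\Z/N)^\times$. For Theorem \ref{main}(ii) we also replace $\Gamma$ by $\Gamma\times\Z/n$, with the second factor acting trivially on $Y$, and allow any type extending one of these. Sections \ref{mod}--\ref{fix} apply to both cases.

In both cases,
\begin{equation}\label{gen}
\text{no equivariant reduction to a maximal parabolic $P$ has }\deg\chi=0.
\end{equation}
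Indeed, up to sign, the orbifold degree is congruent modulo $\Z$ to the element of $\frac1N\Z/\Z$ given by a character $\prod_x\chi\circ w_x\theta^j_x$.

The pairs $(Y,\tau)$ form a Deligne--Mumford stack of finite type over $\Z[1/\#\Gamma]$. Let $\mathfrak S$ be an affine \'etale atlas. By noetherian induction and generic base change \cite[\S6.1]{BBD}, statements about stacks of finite type and constructible complexes over $\mathfrak S$ that hold in characteristic zero also hold for large $p$. We stratify $\mathfrak S$ and invert finitely many primes. We may then assume that the strata are smooth over $\Z$, and that over each stratum the cohomology of the moduli spaces below is lisse and commutes with base change.

\subsection{}
Let $\cH=\cH(Y,\tau)$ be the stack of equivariant $G$-bundles of type $\tau$ with a $\lambda$-connection, semistable on $Y$. The group $\Gm$ scales $\lambda$ and the connection. From now on, $\cM$ is the fiber of $\cH$ at $\lambda=0$, of dimension $2d$, and $\cN$ is the fiber at $\lambda=1$.

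Let $A$ be the $\Gamma$-invariant part of the Hitchin base of $Y$. Let $h:\cM\to A$ be the Hitchin map, and put $\Lambda=h^{-1}(0)$. Let $\eta$ be the first Chern class of $\det R\Gamma(Y,\ad E)^{-1}$ on $\cH$.

\begin{prop}\label{geom}
The following hold in characteristic zero and for large $p$.

{\sf(i)} $\cH$ is a separated Deligne--Mumford stack of finite type, smooth over $\AA^1$ of pure relative dimension $2d$. The stack $\cM$ is symplectic.

{\sf(ii)} The coarse space of $\cH$ has an equivariant locally closed embedding in a projective space with a linear $\Gm$-action. Every orbit $t\mapsto tx$ has a limit as $t\to0$.

{\sf(iii)} The map $h$ is proper, its fibers have dimension at most $d$, and $\eta$ is $h$-ample.
\end{prop}

\begin{proof}
The stack of semistable $\lambda$-connections on $Y$ is of finite type over $\mathfrak S$ for large $p$ \cite[Theorem 1]{HZ1}, and $\cH$ is affine of finite type over it. So it suffices to treat characteristic zero.

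Without $\Gamma$, there is a quasi-projective good moduli space in which limits exist, the Hitchin map is proper, and $\eta$ is ample on the Higgs moduli space \cite{Si1}, \cite[\S10]{Si2}, \cite{Fa}. The good moduli space of $\cH$ is finite over it. To see this, apply the slice theorem \cite{AHR} to the quotient by $\Gamma$ of the nonequivariant stack. Locally this quotient is $[U/H]$, with $U$ affine and $H$ a reductive extension of $\Gamma$ by a group $H_1$. Then $\cH$ is locally a finite union of stacks $[U^{s(\Gamma)}/Z_{H_1}(s)]$, where $s$ runs over splittings of $H\to\Gamma$. Finiteness now follows from Luna's theorem \cite{Lu}.

A nontrivial map $[\AA^1/\Gm]\to\cH$ would give a reduction excluded by \eqref{gen}. So all points are closed and have finite automorphism groups, and the good moduli space is a coarse space. The $\Gamma$-invariant deformation complex is self-dual and has $H^0=0$, hence $H^2=0$. This gives (i). The embedding in (ii) exists by Sumihiro's theorem.

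The symplectic form has weight one, so the repelling sets of the fixed components are isotropic. They cover $\Lambda$, so $\dim\Lambda\le d$. The bound for all fibers follows by semicontinuity and the $\Gm$-action.
\end{proof}

Since $\Gm$ contracts $A$ to $0$ and $h$ is proper, we have $H^*(\cM)=H^*(\Lambda)$.

\subsection{Two lemmas on valuations}
Let $R$ be a discrete valuation ring over $\mathfrak S$, with maximal ideal $\mathfrak m$, valuation $\operatorname{val}$ and fraction field $L$. Finite extensions of $R$ are allowed throughout.

\begin{lem}\label{val}
Let $x\in\cH(L)$ with $\lambda(x)\in R$.

{\sf(i)} If $x$ extends over $R$, then so does $tx$ for every nonzero $t\in R$.

{\sf(ii)} Otherwise there is a nonzero $t\in\mathfrak m$ such that $tx$ extends, with reduction in $\cM\smallsetminus\Lambda$.
\end{lem}

\begin{proof}
Work in the projective closure of the coarse space. In homogeneous coordinates $x_j$ of weights $w_j$, the reduction of $tx$ is governed by $\min_j(\operatorname{val}x_j+w_js)$, where $s=\operatorname{val}t$. On each interval of linearity, the reduction is a fixed point. At a break point it lies on an orbit. The limit of this orbit at $0$ is the fixed point to the right, and its limit at $\infty$ is the fixed point to the left.

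Let $\Sigma$ be the set of $s$ for which the reduction lies in $\cH$. It contains all $s\gg0$, because $\lim_{t\to0}tx\in\Lambda(L)$ and $\Lambda$ is proper. If $\Sigma$ contains an interval, it contains the adjacent break points, because $\cH$ is open. If it contains a break point, it contains the interval to the right, by Proposition \ref{geom}(ii).

So $\Sigma$ is either everything or a half-line $[s_0,\infty)$. This proves (i). In case (ii) we have $s_0>0$, so the reduction at $s_0$ has $\lambda=0$. Its orbit has no limit at $\infty$ in $\cH$, so it is not in $\Lambda$.
\end{proof}

Fix a closed embedding $\rho:G\to\mathrm{GL}_\nu$ over $\Z$, and assume $p>\nu+1$. By a lattice we mean a lattice over the local ring of $Y_R$ at the generic point of the special fiber.

\begin{lem}\label{latt}
Let $(E,\nabla)$ be a rank $\nu$ connection on $Y_L$ that has a $\nabla$-stable lattice, and let $0\ne t\in\mathfrak m$. On any lattice stable under $t\nabla$, the linear operator $t\nabla \bmod t$ has characteristic polynomial $T^\nu$.
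\end{lem}

\begin{proof}
By the theory of elementary divisors, the two lattices have bases that differ by a diagonal matrix with entries in $L^\times$. These entries are constants for $\nabla$. So the two matrices of $t\nabla$ are conjugate, and the first is divisible by $t$.
\end{proof}

\section{Summands of the Hitchin direct image}\label{supp}

\subsection{}
Let $J$ be the regular centralizer group scheme \cite[\S2]{Ng}. Let $\cP\to A$ be the identity component of the Picard stack of equivariant $J$-torsors on $Y$. It is smooth over $A$ and acts on $\cM$. Its Lie algebra is $A^*$, which acts by the Hamiltonian vector fields of the Hitchin functions.

By the decomposition theorem,
\[Rh_*\QQ[2d]\cong\textstyle\bigoplus_k\cF^k[d-k],\]
with $\cF^k$ semisimple perverse. Relative hard Lefschetz gives $\eta^{d-k}:\cF^k\cong\cF^{2d-k}$.

Let $z\in A$ be the generic point of the support of a simple summand. Let $r$ be the dimension of this support, and put $\delta=d-r$. Let $\cM^z$ be the base change of $\cM$ to the strict henselization of $A$ at $z$. Let $\cM_z$ be its closed fiber and $\kappa$ the residue field.

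Let $I_z\subset H^*(\cM^z)=H^*(\cM_z)$ be the image of cohomology with supports in $\cM_z$. It is an ideal, and it is the stalk of the sum of the summands with support $\bar z$. Those contained in $\cF^k$ contribute to degree $k+\delta$. Since $\dim\cM_z\le d$, we get $k+\delta\le2d$, and then $k\ge\delta$ by symmetry. Thus
\begin{equation}\label{range}
I_z\ \text{lies in degrees}\ 2\delta,\dots,2d.
\end{equation}

Let $L_z$ be the free abelian group on the $d$-dimensional irreducible components of $\cM_z$. These are cycles of codimension $\delta$ on the regular stack $\cM^z$. We get a class map and a symmetric form:
\[\cl:L_z\to I_z^{2\delta},\qquad Q_z(c,c')=\deg_\kappa(\eta^r\cdot c\cdot c').\]

\begin{prop}\label{struct}
The following hold in characteristic zero and for large $p$.

{\sf(i)} $\delta\ge0$, and $I_z$ is generated by $\cl(L_z)$ under cup product with $H^1(\cM_z)$.

{\sf(ii)} The form $Q_z$ is semidefinite, and $\cl$ vanishes on its radical.

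{\sf(iii)} If $\delta=0$, each connected component of the geometric fiber at $z$ is a single $\cP_z$-orbit.

The ranks of the $L_z$ and the numbers of components of the $\cM_z$ are bounded.
\end{prop}

\begin{proof}
By \S\ref{setup} we may work over $\mathbb C$. Fix a connected component of the geometric fiber at $z$. It contains a closed $\cP_z$-orbit $O$, whose coarse space is an abelian variety.

A closed point of $O$ spreads out to a subvariety of $\cM$ that is generically \'etale over $\bar z$. So $dh$ has rank at least $r$ at this point. The Hamiltonian vector fields therefore span a space of dimension at least $r$, and $r\le\dim O\le d$. In particular $\delta\ge0$. If $\delta=0$, the fiber is smooth of dimension $d$ by generic smoothness, and (iii) follows.

Each $v\in H_1(\cP_z)$ defines, through the action, a derivation $\iota_v$ of $H^*(\cM_z)$ of degree $-1$. These derivations anticommute. They preserve $I_z$, because $\cP$ is smooth over $A$ and so $v$ extends to a neighborhood of $z$; see \cite[\S7.4]{Ng}.

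The class $\eta|_O$ is ample, and $H_1(\cP_z)$ surjects onto $H_1(O)$. So on our component the alternating form $\iota_w\iota_v\eta$ has rank at least $2r$. Hence there are $v_1,\dots,v_{2r}$ and classes $u_1,\dots,u_{2r}\in H^1$, of the form $\iota_w\eta$, with $\iota_{v_a}u_b=\delta_{ab}$.

The operators $\iota_{v_a}$ and $u_b\cup(-)$ satisfy the Clifford relations. So the part of $I_z$ on this component is a free graded module over the exterior algebra on the $u_b$. Since $2r=2d-2\delta$, by \eqref{range} its generators lie in degree $2\delta$. By purity, cohomology with supports in that degree is spanned by the classes of components of codimension $\delta$. This proves (i).

Finally, $I_z^{2\delta}$ is the stalk of the $\bar z$-part of $\cF^\delta$. This part is primitive, since the $\bar z$-part of $\cF^{\delta-2}$ is zero. It is of type $(\delta,\delta)$, since it is spanned by cycle classes. The Hodge--Riemann relations for projective direct images (\cite[Th\'eor\`eme 5.3.1]{Sa}, \cite{dCM}) say that its duality pairing, twisted by $\eta^r$, is definite. The form $Q_z$ is the pull-back of this pairing by $\cl$. This proves (ii).
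\end{proof}

\section{The inverse Cartier transform and its eigenvalues}\label{cartier}

In this section $p$ is large and we work over $\kk$. Let $F:Y\to Y'$ be the relative Frobenius. A prime marks objects attached to $(Y',\tau)$. Here $\tau$ is the same collection of homomorphisms $\Gamma_y\to G$, so that $F^*$ preserves the type.

\subsection{Splittings}
We first recall the nonequivariant theory. A \emph{splitting} over a point $a$ of the Hitchin base of $Y'$ is an $F^*J_a$-torsor on $Y$ with a connection whose $p$-curvature is the tautological section $\varsigma$. By \cite[Theorems 3.8, 3.12]{CZ}, splittings form a torsor under the Picard stack of $J$-torsors on $Y'$. Twisting $F^*E$ by a splitting identifies Higgs bundles over $a$ with connections whose $p$-curvature has invariants $a$. This identification is equivariant for the Picard stack.

Call a splitting \emph{neutral} if its underlying torsor lies in the identity component of the stack of $F^*J_a$-torsors. By \cite[\S2 and Theorem 1]{HZ2}, neutral splittings form a torsor under the identity component of the Picard stack, and twisting by them identifies the semistable loci.

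We define neutral equivariant splittings in the same way, using the stack of equivariant torsors.

\begin{lem}\label{loc}
{\sf(i)} A neutral equivariant splitting over $U\to A'$ gives a $\cP'$-equivariant isomorphism $\cM'_U\cong\cN_U$. On each geometric fiber, $\eta$ corresponds to $p\eta'$.

{\sf(ii)} Such splittings exist \'etale locally on $A'$, and they can be chosen to differ on overlaps by sections of $\cP'$. Any one given over a point extends to an \'etale neighborhood.
\end{lem}

\begin{proof}
(i) The equivalence of \cite{CZ} is functorial, hence passes to equivariant objects. By neutrality, the twisted bundle is a deformation of $F^*E$, uniformly along a fiber. So it has type $\tau$ and the same class $\eta$ as $F^*E$. By Grothendieck--Riemann--Roch that class is $p\eta'$.

(ii) Choose $j$ with $j\cdot\#\Gamma\equiv1 \bmod p$. The $p$-curvature is additive under tensor products. So for a nonequivariant neutral splitting $\cS$, the object $\big(\bigotimes_{\gamma\in\Gamma}\gamma^*\cS\big)^{\otimes j}$ is a neutral equivariant splitting. The same operation maps the nonequivariant identity component into $\cP'$. It follows also that equivariant splittings form a torsor under a smooth Picard stack, in which neutrality is an open condition. This gives the last assertion.
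\end{proof}

There is a distinguished splitting over $0$. Choose equivariant liftings of $Y$ and $Y'$ modulo $p^2$, and local liftings $F_\alpha$ of $F$. For a local coordinate $x$ on $Y'$, put $\epsilon_{\alpha\beta}=(F_\alpha^*x-F_\beta^*x)/p$. The exponential twist \cite{LSZ} of a nilpotent Higgs bundle $(E,\varphi)$ is glued from
\begin{equation}\label{exp}
\Big(F^*E,\ \nabla^{\rm can}+\tfrac{dF_\alpha}{p}F^*\varphi\Big)\quad\text{by means of}\quad\exp\big(\epsilon_{\alpha\beta}F^*\varphi(\partial_x)\big).
\end{equation}
Its $p$-curvature is $-F^*\varphi$.

The same formulas, with $-\varsigma$ in place of $\varphi$, define an equivariant splitting $\cS_0$ over $0$. It is neutral, as one sees by scaling $\varsigma$ in the cocycle. For large $p$, the map $J_0\to\Aut(E,\varphi)$ commutes with the exponential. So \eqref{exp} is the twist of $(E,-\varphi)$ by $\cS_0$, and it defines a morphism
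\[C:\Lambda'_{\rm red}\to\cN.\]
The sign change is part of the $\Gm$-action, so it has no effect on cohomology.

\subsection{Specialization}
The $p$-curvature gives a morphism $\pi:\cH\to A'\times\AA^1$ \cite[Theorem 2]{HZ1}. It is $\Gm$-equivariant for the $p$-th power of the usual action on $A'$. At $\lambda=0$ it is $h$ followed by the relative Frobenius $A\to A'$.

The morphism $\pi$ is proper by Lemma \ref{val}(ii). Indeed, if $\pi(x)$ is integral and $t\in\mathfrak m$, then $\pi(tx)$ reduces to $0$.

\begin{lem}\label{const}
The complex $\cK=R\pi_*\QQ$ is a pull-back from $A'$.
\end{lem}

\begin{proof}
Write $\cK_\lambda$ for the restriction of $\cK$ to $A'\times\{\lambda\}$. Sections of the connected group $\cP'$ act trivially on perverse cohomology sheaves. So, by Lemma \ref{loc}, $\cK_1$ and $Rh'_*\QQ$ have isomorphic perverse cohomology sheaves, and these are $\Gm$-equivariant. Using the $\Gm$-action on $\cH$, we see that over $\lambda\ne0$ the perverse cohomology sheaves of $\cK$ are pull-backs from $A'$.

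Now $\cK$ is a sum of shifted simple perverse sheaves. It has no vanishing cycles for $\lambda$, since $\cH$ is smooth over $\AA^1$ and $\pi$ is proper. So no summand is supported on $\lambda=0$; compare \cite[\S10.1]{DGT}. Each summand is therefore the intermediate extension of a pull-back, hence is itself a pull-back.
\end{proof}

Restriction thus gives canonical multiplicative isomorphisms
\[\cK_0\cong\cK_1,\qquad H^*(\cM)\cong H^*(\cH)\cong H^*(\cN).\]
Extend $\cS_0$ to an \'etale neighborhood $U$ of $0\in A'$. Over $U$ we obtain
\[\Phi_Y:\ \cK_0\cong\cK_1\cong Rh'_*\QQ .\]
On the stalk at $0$, this is the composite
\begin{equation}\label{PhiY}
H^*(\cM)\cong H^*(\cN)\xrightarrow{\ C^*\ }H^*(\Lambda')\cong H^*(\cM').
\end{equation}

Let $q=p^f$ and $Y_i=Y^{(p^i)}$, so that $Y_f=Y_0=Y$. After an extension of bounded degree, each $(Y_i,\tau)$ is an $\F_q$-point of a stratum of $\mathfrak S$. Lift it to $W=W(\F_q)$ within that stratum, with $Y_f=Y_0$. Define
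\[\Phi=\Phi_{Y_{f-1}}\circ\dots\circ\Phi_{Y_0},\qquad\Psi=\Fr^*\circ\,\Phi.\]
The composite of the maps between the Hitchin bases is the Frobenius of $A$. So $\Psi$ is an automorphism of $Rh_*\QQ$ over an \'etale neighborhood $U$ of $0\in A$, and it acts on every stalk by a ring automorphism.

All maps in \eqref{PhiY} are defined over $\F_q$, so $\Phi$ commutes with $\Fr^*$ on $H^*(\cM)$. The operators $\Psi$ and $\Fr^*$ preserve the perverse filtration, hence so does $\Phi$.

\subsection{Proof of Theorem \ref{phi}(ii)}
Call a number \emph{of level $k$} if it is $q^k$ times a root of unity of bounded order. An endomorphism of a semisimple perverse sheaf satisfies any polynomial equation that it satisfies on the generic stalks of its summands. So it suffices to show the following: for each generic point $z\in U$ of a support, the eigenvalues of $\Psi$ on $I_z^{k+\delta}$ have level $k$.

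By Proposition \ref{struct}(i) and multiplicativity, this follows from the next two lemmas.

\begin{lem}
The eigenvalues of $\Psi$ on $I_z^{2\delta}$ have level $\delta$.
\end{lem}

\begin{proof}
Consider one step $\Phi_Y$, and let $z'\in A'$ be the image of $z$. The residue fields satisfy $[\kappa:\kappa']=p^r$. Base change $\cH$ to the strict henselization at $z'$. Its closed fiber $\cH_{z'}$ is proper over $\AA^1_{\kappa'}$.

By Lemma \ref{loc}(ii) and the $\Gm$-action, over $\lambda\ne0$ this fiber is an \'etale locally trivial bundle with fiber $\cM'_{z'}$ and connected structure group. So each $c\in L_{z'}$ extends uniquely to a cycle $\bar c$ on $\cH_{z'}$ that is flat over $\AA^1$ and restricts to $c$ at $\lambda=1$.

Intersecting $\bar c$ with the divisor $\lambda=0$ gives an \emph{integral} cycle $\sigma(c)\in L_z$. Since cycle classes specialize,
\[\Phi_Y(\cl\sigma(c))=\cl c.\]

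The degree over $\kappa'$ of $\eta^r\cdot\bar c\cdot\bar c'$ on the fiber over $\lambda$ does not depend on $\lambda$. At $\lambda=1$ it equals $p^rQ_{z'}(c,c')$, by Lemma \ref{loc}(i). At $\lambda=0$ it equals $[\kappa:\kappa']\,Q_z(\sigma c,\sigma c')$. Hence $\sigma$ preserves the forms.

Next, Frobenius conjugation $c\mapsto c^{\Fr}$ is an isometry $L_z\to L_{\Fr z}$, and $\Fr^*\cl(c^{\Fr})=q^\delta\cl(c)$. Composing it with the $f$ maps $\sigma$, we see that $q^\delta\Psi^{-1}$ is induced by an endomorphism of $L_z$ that preserves $Q_z$. By Proposition \ref{struct}(ii), it acts through an isometry of a definite lattice of bounded rank. Such an isometry has bounded order.
\end{proof}

\begin{lem}
For every $z\in U$, the eigenvalues of $\Psi$ on $H^1(\cM_z)$ have level $1$.
\end{lem}

\begin{proof}
By \eqref{range}, only the summands of $\cF^0$ and $\cF^1$ with $\delta=0$ can contribute to $H^1(\cM_z)$. A contribution from $\cF^0\cong\cF^{2d}$ would produce a class in $H^{2d+1}(\cM_z)=0$. So only the part of $\cF^1$ with $\delta=0$ contributes, and we may assume that $z$ is a generic point with $\delta=0$.

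By Proposition \ref{struct}(iii), the action then gives an injection
\begin{equation}\label{coact}
H^1(\cM_z)\hookrightarrow H^1(\cP_z)\otimes H^0(\cM_z).
\end{equation}

The group $\cP'$ acts on the whole family $\cH$. A torsor $\mathcal T$ acts by twisting by $F^*\mathcal T$, through the canonical map from $F^*J$ to the centralizer of the $p$-curvature. At $\lambda=1$ this is the usual action on $\cM'$, by Lemma \ref{loc}(i).

At $\lambda=0$ the $p$-curvature is $\varphi^{[p]}$. The canonical map is then the Verschiebung $V_J:J^{(p)}\to J$ followed by $J\to\Aut(E,\varphi)$. This is a universal identity of homomorphisms over $\operatorname{Lie}G$. By flatness it can be checked at regular semisimple elements, where both maps are the identity of $T$. In particular, the image commutes with the $\lambda$-connection for every $\lambda$, so the action is well defined.

Thus at $\lambda=0$ the group $\cP'$ acts through
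\[V:\cP'\to\cP,\qquad \mathcal T\mapsto V_{J*}F^*\mathcal T.\]
Pulling back a $J$-torsor by the absolute Frobenius is the same as pushing it out along $J\to J^{(p)}$. So the relative Frobenius $\cP\to\cP'$ followed by $V$ is multiplication by $p$.

Specialization commutes with the action of $\cP'$, so \eqref{coact} intertwines $\Phi_Y$ with $V^*\otimes\Phi_Y$. After $f$ steps, it intertwines $\Psi$ with $[q]^*\otimes\Psi$. Now $[q]^*=q$ on $H^1(\cP_z)$, and $\Psi$ acts on $H^0(\cM_z)$ by permuting a bounded number of components.
\end{proof}

\section{A fixed point formula}\label{fix}

Put $K=W[1/p]$. A hat denotes $p$-adic completion. For a stack $\cQ$ over $W$, the $\bar K$-points of the rigid generic fiber $\hat\cQ_K$ are the $\bar K$-points of $\cQ$ that extend over $\cO_{\bar K}$. We call them \emph{integral}.

\subsection{}
Let $\cQ$ be a separated Deligne--Mumford stack of finite type, smooth over $W$ of pure relative dimension $D$. Let $Z$ be a flat $W$-scheme, and let $u:Z\to\cQ$ be proper, and finite of constant degree $b$ on generic fibers.

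The fundamental cycle of $Z$ over $W$ defines a trace map $Ru_*\QQ\to\QQ$, compatible with base change. We write $u_*$ for the induced map on cohomology.

\begin{lem}\label{lef}
Let $v:\hat Z\to\hat\cQ$ be a morphism that maps the special fiber into a closed substack $\Omega$ proper over $\F_q$. Suppose that on generic fibers $v=\phi\circ u$, for an endomorphism $\phi$ of $\hat\cQ_K$. Suppose also that for each integral $x$ and each $\alpha:\phi(x)\cong x$, the induced map $d\phi$ on $T_x\cQ$ does not have the eigenvalue $1$.

Then the number of isomorphism classes of integral points fixed by $\phi$ equals
\[b^{-1}\str\big(u_*v^*\mid H^*(\cQ_\kk)\big).\]
\end{lem}

\begin{proof}
The diagonal $\Delta$ of $\cQ$ is finite and unramified. Consider the perfect complex
\[\mathcal E=L(u,v)^*\Delta_*\cO\]
on $\hat Z$. Its support is contained in $u^{-1}(\Omega)$, so it is proper over $W$. Hence $R\Gamma(\mathcal E)$ is a perfect complex of $W$-modules, and $\mathcal E$ has the same Euler characteristic on the two fibers.

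\emph{Generic fiber.} The fixed points are isolated, hence finite in number. Let $x$ be one, and write the completion of $\cQ_{\bar K}$ at $x$ as $[\operatorname{Spf}\cO_x/\Aut x]$. The pull-back of $Z$ to $\operatorname{Spf}\cO_x$ is given by a finite $\cO_x$-algebra $\cO'$ of rank $b$. It is an $\Aut x$-torsor over the completion of $Z_{\bar K}$ along $u^{-1}(x)$.

Over $\cO'$, the complex $\mathcal E$ is a sum of Koszul complexes, one for each of the $\#\Aut x$ isomorphisms $\alpha$. By the hypothesis on $d\phi$, each is the Koszul complex of a regular system of parameters of $\cO_x$. So each has Euler characteristic $b$. Dividing by the degree $\#\Aut x$ of the torsor, we find that $x$ contributes $b$.

\emph{Special fiber.} Here $\dim Z_\kk=D=\operatorname{codim}\Delta$. By deformation to the normal cone and Riemann--Roch, the Euler characteristic is the degree of the zero-cycle $\Delta^![Z_\kk]$; see \cite[\S18.3]{Fu} and \cite[\S3]{Vi}.

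The class of $\Delta$ restricts to an element of
\[H^*_c(\cQ_\kk\times\Omega_\kk)=H^*_c(\cQ_\kk)\otimes H^*(\Omega_\kk).\]
Under Poincar\'e duality this element is the restriction map $H^*(\cQ_\kk)\to H^*(\Omega_\kk)$. The degree in question is the integral over $Z_\kk$ of its pull-back by $(u,v)$. This integral is $\str(u_*v^*)$.
\end{proof}

\subsection{Frobenius pull-back}
Consider two consecutive lifted curves $Y=Y_i$ and $Y'=Y_{i+1}$. An integral connection on $Y'$ can be pulled back by local liftings $F_\alpha$ of Frobenius, and the pull-backs are glued by the Taylor series. We denote this operation by $F^*$. It need not preserve semistability modulo $p$, so we modify the source.

Let $\cH'_p$ be the fiber of $\cH'$ at $\lambda=p$. Multiplication by $p$ identifies $\cN'_K$ with $\cH'_{p,K}$. Take the normalization of $\cN'\times_W\cH'_p$ in the graph of this identification. It is proper over $\cN'$ by Lemma \ref{val}(i).

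Choose a finite cover of it by a normal flat $W$-scheme $Z$, of constant degree $b$. Such a cover exists by \cite[16.6]{LM}, after repeating components if necessary. We obtain maps
\[u:Z\to\cN',\qquad w:Z\to\cH'_p,\]
with $w=p\cdot u$ on generic fibers.

\begin{lem}\label{corr}
There is a morphism $v:\hat Z\to\hat\cN$ which equals $F^*\circ u$ on generic fibers and $C\circ w$ on $Z_{\kk,\rm red}$. Moreover, $b^{-1}u_*v^*=\Phi_Y$ under the identifications $H^*(\cN_\kk)=H^*(\cM_\kk)$ and $H^*(\cN'_\kk)=H^*(\cM'_\kk)$.
\end{lem}

\begin{proof}
Let $(E,\mathsf D)$ be the family of $p$-connections given by $w$. Apply Lemma \ref{latt} at the generic points of the special fiber of $Z$. As $Z$ is normal, it follows that $\mathsf D\bmod p$ has characteristic polynomial $T^\nu$ on $\rho(E)$ over the whole special fiber. In particular, $w$ maps $Z_{\kk,\rm red}$ into $\Lambda'$.

By Cayley--Hamilton, $\mathsf D(\partial_x)^j$ is divisible by $p^{\lfloor j/\nu\rfloor}$ on $\rho(E)$. Since $p>\nu+1$, the series
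\[\sum_{j\ge0}\frac{\epsilon_{\alpha\beta}^{\,j}}{j!}\,\mathsf D(\partial_x)^j\]
has integral terms and converges. After inverting $p$, it is the Taylor series of the $G$-connection $\mathsf D/p$. By flatness it therefore respects the $G$-structure and satisfies the cocycle condition.

It glues the integral connections $(F_\alpha^*E,\,p^{-1}F_\alpha^*\mathsf D)$ to an equivariant connection on $Y$. Modulo $p$ the construction is \eqref{exp}. So the result is semistable of type $\tau$, and it defines $v$.

Let $x\in H^*(\cN_\kk)$, and let $y\in H^*(\cH'_\kk)$ be the class that restricts to $C^*x$ on $\Lambda'$. Then $v^*x=w^*y$. By \eqref{PhiY}, we must show that $u_*w^*y=b\cdot y|_{\lambda=1}$.

The cohomology groups of $\cH'$ and $\cN'$ are lisse over $W$ and commute with base change. So this can be checked on the geometric generic fiber. There $w=p\cdot u$, and $\Gm$ acts trivially on cohomology.
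\end{proof}

Let $\phi$ be the composite of the $f$ operations $F^*$. It is an endomorphism of $\hat\cN_K$, namely pull-back by the $q$-Frobenius of $Y$.

\begin{prop}\label{count}
The number of isomorphism classes of integral points of $\cN$ fixed by $\phi^m$ equals $\str\Phi^m$.
\end{prop}

\begin{proof}
Let $\cQ$ be the product of the stacks $\cN(Y_i,\tau)$ over $i\in\Z/fm$. Take the product of the correspondences of Lemma \ref{corr}. It shifts the factors cyclically, and $v$ maps its special fiber into the product of the proper substacks $C(\Lambda')$.

The fixed classes of this correspondence are those of $\phi^m$. The supertrace of a cyclic shift of a tensor product is the supertrace of the composite, which here is $\Phi^m$. Likewise, the differential of the correspondence has the eigenvalue $1$ only if $d\phi^m$ does. That is excluded by Lemma \ref{isoc}(ii) below, so Lemma \ref{lef} applies.
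\end{proof}

\section{$F$-isocrystals and their companions}\label{end}

\subsection{}\label{ss}
By an $F$-isocrystal with group $G$ we mean an exact tensor functor from $\operatorname{Rep}G$ to $F$-isocrystals with coefficients in $\bar K$.

Consider either an equivariant convergent $F$-isocrystal with group $G$ of type $\tau$ on $Y$, or an $\ell$-adic Weil local system of type $\theta$. Its geometric monodromy group $H$ lies in no proper parabolic, by genericity. So $H$ is reductive and has finite centralizer.

The radical of $H^\circ$ is unipotent, by \cite[1.3.8]{De1} and \cite[Theorem 4.9]{Cr}. So $H^\circ$ is semisimple, and $N_G(H)/H$ is finite. Hence the arithmetic monodromy group also has identity component $H^\circ$.

Therefore, in any representation of $G$, all irreducible constituents have determinant of finite order. They are pure of weight $0$ by \cite{La} and \cite{Ab}. In the $\ell$-adic case the Weil structure is \'etale \cite[1.3.14]{De1}.

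\begin{lem}\label{isoc}
{\sf(i)} Pairs $(x,\alpha)$, with $x$ an integral point of $\cN$ and $\alpha:\phi^m(x)\cong x$, are equivalent to equivariant convergent $F$-isocrystals with group $G$ of type $\tau$ on $Y_{\F_{q^m}}$.

{\sf(ii)} At such a pair, $d\phi^m$ does not have the eigenvalue $1$.
\end{lem}

\begin{proof}
(i) An integral connection with a Frobenius structure is a convergent $F$-isocrystal \cite[\S\S2.4--2.5]{Be}.

Conversely, such an $F$-isocrystal gives a connection $x\in\cN(\bar K)$, since all connections are semistable in characteristic zero. The connection $\rho(x)$ has a $\nabla$-stable lattice, because convergent $F$-isocrystals come from crystals \cite[\S2]{Og}. If $x$ were not integral, Lemma \ref{val}(ii) would give a multiple $tx$ whose reduction is a Higgs bundle that is not nilpotent. This contradicts Lemma \ref{latt}.

(ii) The tangent space is $H^1_{\rm rig}(Y,\ad x)^\Gamma$, and $d\phi^m$ is its Frobenius. Since $\ad x$ is pure of weight $0$ and $Y$ is smooth and proper, this space is pure of weight $1$ \cite{Ke1}.
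\end{proof}

\subsection{}
Return to the original group $\Gamma$ and the type $\theta$. Choose an isomorphism $\Ql\cong\bar K$ that matches our identification of $\mu_N$ with the Teichm\"uller one. The sign convention relating inertia to $\Gamma_y$ is immaterial, since a Chevalley involution of $G$ exchanges $\theta$ and $\theta^{-1}$.

\begin{prop}\label{comp}
There is a bijection, preserving automorphism groups, between isomorphism classes of $G(\Ql)$-local systems of type $\theta$ on $(X\smallsetminus S)_{\F_{q^m}}$ and isomorphism classes of the $F$-isocrystals in Lemma \ref{isoc}.
\end{prop}

\begin{proof}
We use Drinfeld's theorem \cite[Theorem 1.4.1 and \S7]{Dr2}. For a smooth curve over a finite field, it identifies the $\ell$-adic and the overconvergent pro-semisimple completions of the fundamental group. The identification is compatible with Frobenius conjugacy classes on all finite \'etale covers.

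Apply it to $X\smallsetminus S$. We get a bijection $\sigma\leftrightarrow\sigma'$, preserving centralizers, between objects with group $G$ whose monodromy has semisimple identity component. By \S\ref{ss}, our objects are among these. It remains to compare the conditions at $S$.

Suppose that the pull-back of $\sigma$ extends over $Y$. By \cite{Ab}, $\rho\sigma$ has a crystalline companion on $Y$. By Chebotarev's theorem, this companion extends $\rho\sigma'$. The $G$-structure and the $\Gamma$-action extend too, since restriction to a dense open subset is fully faithful \cite[Theorem 5.2.1]{Ke2}. The converse is proved in the same way. This argument also shows that the Frobenius traces of $\sigma$ and $\sigma'$ agree at every point of $Y$, in every representation of $G$.

Let $y\in Y$ lie over $S$; it is rational after the extension made in \S\ref{setup}. Let $\gamma\in\Gamma_y$ and $j\ge1$. Apply the previous paragraph to the twist of $Y$ by $\gamma$ over $\F_{q^{mj}}$. We find that the traces of $\gamma\Fr_y^j$ on the two fibers at $y$ agree.

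As $\Fr_y$ is invertible, these traces satisfy a linear recurrence in $j$ with nonzero constant term. So they agree for $j=0$ as well. Thus $\gamma$ has the same trace on the two sides in every representation of $G$, and the types agree.
\end{proof}

\subsection{End of the proofs}
Consider a geometric object with finite automorphism group that is fixed by Frobenius. Its Frobenius structures form a torsor under this group, which acts on them by twisted conjugation. So their groupoid has cardinality one.

Hence $n_m$ is the groupoid cardinality of the local systems in Proposition \ref{comp}. In the same way, the number in Proposition \ref{count} is the groupoid cardinality of the $F$-isocrystals. This proves Theorem \ref{phi}(i).

\begin{proof}[Proof of Theorem \ref{main}]
Replace $\F_q$ by the bounded extension used above. Let $m$ be divisible by the orders of the roots of unity in Theorem \ref{phi}(ii). Since $\Phi$ commutes with $\Fr^*$, the operators $\Phi^m$ and $q^{km}(\Fr^*)^{-m}$ have the same eigenvalues on $\gr_kH^j(\cM)$.

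Relative hard Lefschetz gives an isomorphism
\[\eta^{d-k}:\gr_kH^j(\cM)\cong\gr_{2d-k}H^{j+2d-2k}(\cM).\]
It takes a Frobenius eigenvalue $\beta$ to $\beta'=q^{d-k}\beta$, and $q^k/\beta=q^d/\beta'$. By Poincar\'e duality and the Grothendieck--Lefschetz formula,
\begin{equation}\label{fin}
\str\Phi^m=q^{md}\str\big((\Fr^*)^{-m}\mid H^*(\cM)\big)=q^{-md}\cdot\#\cM(\F_{q^m}).
\end{equation}
This proves (i).

For (ii), choose a bounded integer $n$ that kills the automorphism groups of all points of $\cH$. An equivariant object for $\Gamma\times\Z/n$ is then a $\Gamma$-equivariant object together with an automorphism. So the inertia stack of $\cM$ is the disjoint union of the Higgs stacks for the types $\tau$ extending $\theta$.

Apply Proposition \ref{count}, Lemma \ref{isoc} and \eqref{fin} to each such $\tau$, and add the results. The right-hand side of (ii) becomes the groupoid cardinality of $F$-isocrystals of type $\theta$ equipped with an automorphism. This is the number of isomorphism classes of such $F$-isocrystals, which is $n^{\rm ar}_m$ by Proposition \ref{comp}.
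\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We have $H^*(\cM_\kk)\cong H^*(\cN_\kk)$ by Lemma \ref{const}. The latter is isomorphic to $H^*(\mathcal B)$, by lifting to characteristic zero and the Riemann--Hilbert correspondence. Enlarge $e$ so that the connected components of $\cM$ are defined over $\F_{q^e}$. The assertions now follow from Theorem \ref{main}(i) and the Weil bounds for $H^*_c(\cM)$.
\end{proof}

\begin{thebibliography}{dCMSZ}
\small
\bibitem[Ab]{Ab} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).
\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[Be]{Be} P. Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a supports propres}, pr\'epublication IRMAR (1996).
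\bibitem[CZ]{CZ} T.-H. Chen, X. Zhu, \emph{Non-abelian Hodge theory for algebraic curves in characteristic $p$}, Geom. Funct. Anal. 25 (2015).
\bibitem[Cr]{Cr} R. Crew, \emph{$F$-isocrystals and their monodromy groups}, Ann. Sci. ENS 25 (1992).
\bibitem[dCKS]{dCKS} M. de Cataldo, Y.-J. Kim, C. Schnell, \emph{Meromorphic group actions and the support theorem for Lagrangian fibrations}, arXiv:2607.12312.
\bibitem[dCMSZ]{dCMSZ} M. de Cataldo, D. Maulik, J. Shen, S. Zhang, \emph{Cohomology of the moduli of Higgs bundles on a curve via positive characteristic}, arXiv:2105.03043.
\bibitem[dCM]{dCM} M. de Cataldo, L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. ENS 38 (2005).
\bibitem[dCZ]{dCZ} M. de Cataldo, S. Zhang, \emph{A cohomological non abelian Hodge theorem in positive characteristic}, arXiv:2104.12970.
\bibitem[De1]{De1} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
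\bibitem[De2]{De2} P. Deligne, \emph{Comptage de faisceaux $\ell$-adiques}, Ast\'erisque 369 (2015).
\bibitem[DGT]{DGT} G. Dobrovolska, V. Ginzburg, R. Travkin, \emph{Moduli spaces, indecomposable objects and potentials over a finite field}, arXiv preprint (2016).
\bibitem[Dr1]{Dr1} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. 15 (1981).
\bibitem[Dr2]{Dr2} V. Drinfeld, \emph{On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field}, Adv. Math. 327 (2018).
\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993).
\bibitem[Fu]{Fu} W. Fulton, \emph{Intersection theory}, Springer, 1998.
\bibitem[GR]{GR} D. Gaitsgory, S. Raskin, \emph{Geometric Langlands in positive characteristic from characteristic zero}, arXiv:2508.02237.
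\bibitem[HZ1]{HZ1} A. Fernandez Herrero, S. Zhang, \emph{Meromorphic Hodge moduli spaces for reductive groups in arbitrary characteristic}, arXiv:2307.16755.
\bibitem[HZ2]{HZ2} A. Fernandez Herrero, S. Zhang, \emph{Semistable non abelian Hodge theorem in positive characteristic}, arXiv:2310.09923.
\bibitem[Ke1]{Ke1} K. Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. 142 (2006).
\bibitem[Ke2]{Ke2} K. Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).
\bibitem[La]{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem[LF]{LF} \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.
\bibitem[LM]{LM} G. Laumon, L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.
\bibitem[LSZ]{LSZ} G. Lan, M. Sheng, K. Zuo, \emph{Nonabelian Hodge theory in positive characteristic via exponential twisting}, arXiv:1312.0393.
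\bibitem[Lu]{Lu} D. Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math. 29 (1975).
\bibitem[Ng]{Ng} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).
\bibitem[OA]{OA} OpenAI, \emph{The restricted geometric Langlands equivalence in positive characteristic}, preprint (2026).
\bibitem[Og]{Og} A. Ogus, \emph{$F$-isocrystals and de Rham cohomology II}, Duke Math. J. 51 (1984).
\bibitem[Sa]{Sa} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).
\bibitem[Si1]{Si1} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem[Si2]{Si2} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62 (1997).
\bibitem[Vi]{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
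\bibitem[Yu1]{Yu1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. 197 (2023).
\bibitem[Yu2]{Yu2} H. Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, arXiv:2304.06637.
\bibitem[Yu3]{Yu3} H. Yu, \emph{Number of cuspidal automorphic representations and Hitchin's moduli spaces}, arXiv:2110.13858.
\end{thebibliography}

\end{document}
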